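\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{parskip}

\title{Superheavy Skeleta and Log Canonical Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{set}[prop]{Setting}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Cont}{Cont}

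\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $M$ be a smooth complex projective variety of dimension $n$ with a K\"ahler form $\omega$, and let $D$ be an effective $\Q$-divisor Poincar\'e dual to $[\omega]$. The complement $X=M\setminus D$ carries a natural Liouville flow, with skeleton $L$. For $0<\sigma\leq 1$, let $K_\sigma$ be the closure of the image of $X$ under the flow for time $\log\sigma$. These sets shrink from $K_1=M$ to $K_0:=L$, and $K_\sigma$ contains the fraction $\sigma^n$ of the volume.

Gathercole \cite{G} found a value of $\sigma$ beyond which such sets are superheavy, when $M$ is monotone and the strata of $D$ admit commuting local circle actions. We determine the exact threshold, on every Fano manifold and for divisors with arbitrary singularities. Superheaviness refers to the fundamental class, with ground field $\Q$ unless otherwise stated.

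\begin{thm}\label{main}
Let $M$ be a Fano manifold, $\omega$ any K\"ahler form in $c_1(M)$, and $D$ any effective anticanonical $\Q$-divisor. For $\sigma\in[0,1]$,
\[
K_\sigma\text{ is superheavy}\quad\Longleftrightarrow\quad \sigma\geq 1-\lct(M,D).
\]
In particular, the skeleton is superheavy if and only if $(M,D)$ is log canonical.
\end{thm}

Here $\lct$ denotes the log canonical threshold. When the skeleton fails to be superheavy, we obtain a non-displaceable set disjoint from it.

\begin{cor}\label{heavy}
In the situation of Theorem \ref{main}, if $(M,D)$ is not log canonical, then the boundary of $K_{1-\lct(M,D)}$ is heavy.
\end{cor}

The sufficient condition holds without monotonicity, in the following form.

\begin{thm}\label{general}
Let $(M,\omega,D)$ be arbitrary as above, and let $\tau>0$ be such that $K_M+\tau D$ is nef. If $\sigma\in[0,1]$ and $\sigma\geq 1-\lct(M,D)/\tau$, then $K_\sigma$ is superheavy. Moreover, every continuous $G:M\to\R$ satisfies
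\begin{equation}\label{bound}
c([M],G)\leq \max_{K_\sigma}G+\frac n\tau .
\end{equation}
\end{thm}

For example, if $K_M$ is nef then $\tau$ can be arbitrarily small. In that case the skeleton is superheavy however singular $D$ is.

Neither monotonicity nor the choice of ground field can be dropped from Theorem \ref{main}. For non-monotone classes the threshold is not even a function of $(M,\omega)$ and $\lct(M,D)$ (see Section \ref{examples}), and we do not determine it in general.

\subsection{Key Idea}
Let $\rho$ be the function with sublevel sets $K_\sigma$, and let $H=\max(\rho-\sigma,0)$. A change of variables turns holomorphic discs in $M$ into solutions of Floer's equation for Hamiltonians close to $\pm mH$. Contact of order $m$ with $D$ changes the action by $(1-\sigma)m$. By a theorem of Musta\c t\u a, it imposes at least $m\lct(M,D)$ conditions. Comparing these numbers gives Theorem \ref{general}, with no need to understand Reeb orbits.

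The converse is harder, since it needs a non-vanishing result in the quantum cohomology of an arbitrary Fano manifold. When $\lct(M,D)<1$, a bubble costs more dimensions than it frees from a contact condition. Suitable contact conditions therefore define $S^1$-equivariant classes $b_1,b_2,\ldots\in H^*(M)[q,\hbar]$. If $K_\sigma$ were superheavy below the threshold, $b_k$ would be divisible by a high power of $\hbar$ for large $k$. The Artin--Rees lemma would then give a relation $b_k=\hbar\sum_if_ib_i$ with $f_i\in\Q[q,\hbar]$.

We show that the same relation would hold between certain series $I_k(\hbar)$ with non-negative coefficients, which measure spaces of rational curves through a very general point. For $\CP^1$ with a double point, these are modified Bessel functions of $2/\hbar$. B\'ezout's inequality shows that all the $I_k$ have the same order of growth as $\hbar\to0^+$, which rules out the relation.

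\subsection{Background}
Heavy and superheavy sets were introduced by Entov and Polterovich \cite{EP}. Rigidity of skeleta was proved in the Calabi--Yau and negatively monotone settings in \cite{TV,Sun}. Borman, Sheridan and Varolgunes \cite{BSV} showed that $K_\sigma$ is SH-full above a critical value, for normal crossings divisors in monotone manifolds.

Gathercole \cite{G} proved superheaviness for stratified subvarieties with a system of commuting Hamiltonians and an adapted primitive. His critical value is computed from the weights and actions of the circle actions. He constructed such systems for curves with quasihomogeneous singularities in surfaces, and in two three-dimensional examples. His general framework allows non-algebraic $M$, which ours does not.

For smooth divisors, Jo and Kang \cite{JK} prove that the critical hypersurface is heavy provided that a certain class in $QH^*(D)$ is not nilpotent. Corollary \ref{heavy} needs neither smoothness nor a hypothesis on quantum cohomology.

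Several of our tools come from elsewhere. The description of $\lct$ by jets is from \cite{Mu,ELM}. McLean \cite{McL} recovered the $\lct$ of an isolated hypersurface singularity from Floer cohomology. PSS maps with tangency conditions along normal crossings divisors appear in \cite{GP}. The use of equivariant volumes of quasimap spaces to solve the quantum differential equation goes back to Givental \cite{Gi} and Braverman \cite{Br}.

\subsection{Outline}
Section \ref{prelim} collects the results we quote. In Section \ref{ham} we construct our Hamiltonians and prove Theorem \ref{general}. Section \ref{based} is algebraic, and estimates the series $I_k$. In Section \ref{classes} we define the classes $b_k$ and bound their divisibility by $\hbar$. Theorem \ref{main} and Corollary \ref{heavy} are proved in Section \ref{mainsec}, and Section \ref{examples} contains examples.

\section{Preliminaries}\label{prelim}

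\subsection{Spectral Invariants}
Write $z=e^{2\pi(s+it)}$ and $\Delta=\{|z|\leq1\}$. A \emph{datum} on a domain in $\CP^1$ is a family $(J_z,G_z)$ of compatible almost complex structures and Hamiltonians, with $G_z=0$ near $0$ and $\infty$. Its \emph{solutions} are the maps $u$ to $M$ with
\[
\partial_su+J_z(\partial_tu-X_{G_z})=0,\qquad \iota_{X_G}\omega=-dG .
\]
Equivalently, the graph $\tilde u$ is holomorphic for the almost complex structure which is $J_z$ on the fibres, makes the projection holomorphic, and preserves the orthogonal complement of the fibres with respect to $\omega-d(G\,dt)$. The topological energy of a solution is
\begin{equation}\label{energy}
\mathcal E(u)=\int\tilde u^*(\omega-d(G\,dt))=\int\left(|\partial_su|^2-(\partial_sG)(u)\right)ds\,dt .
\end{equation}
A finite energy solution on $\C$ caps an orbit, whose action is $-\mathcal E(u)$.

We use the spectral invariants $c(a,G)$ with the conventions of \cite{EP}, and put $c(G)=c([M],G)$. They are monotone and $1$-Lipschitz in $G$, so they extend to continuous functions. Let $\zeta(G)=\lim_{m\to\infty} c(mG)/m$. A compact set $K$ is superheavy if $\zeta(G)\leq\max_KG$ for all $G$, and heavy if $\zeta(G)\geq\min_KG$ for all $G$. For non-degenerate $G$, with $\overline G_t=-G_{-t}$, we use the following facts.

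\begin{enumerate}
\item[(F1)] Any datum on $\C$ which for large $s$ is independent of $s$, with Hamiltonian $G$, has a finite energy solution with $\mathcal E(u)\leq-c(G)$.
\item[(F2)] The triangle inequality gives $c(a,G)\geq c(a,0)-c(\overline G)$.
\item[(F3)] If $M$ is monotone, the boundary depth of $G$ is at most $c(G)+c(\overline G)$ \cite{KS}. That is, a boundary in $CF(G)$ has a primitive whose action exceeds its own by at most this amount.
\end{enumerate}

Fact (F1) is part of the construction of the PSS map. The cycle representing $[M]$ contains an orbit of action at least $c(G)$, so the corresponding compactified moduli space is non-empty. Discarding bubbles and Floer cylinders decreases $\mathcal E$. See \cite[Chapter 12]{MS} for semipositive $M$. For other $M$ the spectral invariants are defined by virtual techniques \cite{FOOO}, which we use only through (F1) and the formal properties above.

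\subsection{Contact Loci}
Fix $N$ such that $ND$ is integral and very ample. Fix a log resolution $\pi:Y\to M$ which is an isomorphism over $X$, and write
\[
\pi^*D=\sum B_iE_i,\qquad K_Y=\pi^*K_M+\sum(A_i-1)E_i,\qquad
\lambda:=\lct(M,D)=\min_i\frac{A_i}{B_i}.
\]
For a holomorphic germ $v:(\C,0)\to M$, let $\ord v\in\frac1N\mathbb Z\cup\{\infty\}$ be the order of $v^*D$ at $0$. Let $M_\ell$ be the smooth variety of $\ell$-jets of such germs, and $\jet(v)\in M_\ell$ the jet of $v$. For $\ell\geq Nm$, the condition $\ord\geq m$ defines a closed subvariety $\Cont^{\geq m}\subset M_\ell$. By \cite{Mu},
\begin{equation}\label{mustata}
\codim_\C\Cont^{\geq m}\geq\lambda m .
\end{equation}
We also use \cite[Theorem 2.1]{ELM}: for large $\ell$, the arcs in $Y$ which have order $\nu$ along $E_i$ and miss the other $E_{i'}$ project to an irreducible constructible subset of $M_\ell$ of codimension $\nu A_i$.

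Let $J_M$ be the complex structure of $M$. We call $(J_M,0)$ the \emph{trivial} datum.

\begin{lem}\label{transversality}
Consider a datum on $\CP^1$ which is trivial near $0$. After a generic small perturbation of $G$ over any given annulus, all solutions are regular, and $u\mapsto(\jet(u),u(\infty))$ is transverse to any given countable collection of smooth maps to $M_\ell\times M$. The same holds in families, and for $\jet(u)$ when the domain is $\C$ with a non-degenerate end.
\end{lem}
\begin{proof}
Restrict the linearised operator to sections with vanishing $\ell$-jet at $0$ and vanishing value at $\infty$. This is a Cauchy--Riemann operator on a twisted bundle. Since $G$ depends on $z$, its variations produce arbitrary inhomogeneous terms over the annulus. An element of the cokernel which annihilates these vanishes on the annulus, hence everywhere by unique continuation. So the universal evaluation map is a submersion, and the Sard--Smale theorem applies.
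\end{proof}

\section{Construction of Hamiltonians}\label{ham}

\subsection{The Liouville Coordinate}
\begin{set}\label{kahler}
Normalise $d^c$ so that $d^c\log|z|^2=dt$. Let $\varphi:M\to[-\infty,-1]$ satisfy $\omega+dd^c\varphi=[D]$ as currents. Then $\theta=-d^c\varphi$ is a primitive of $\omega$ on $X$. The Liouville field $Z$, defined by $\iota_Z\omega=\theta$, equals $-\frac1{4\pi}\nabla\varphi$. Its flow $\psi^t$ exists for all negative times.

Let $T(x)\in(0,\infty]$ be the forward time of existence of the flow from $x$. Put $\rho=e^{-T}$ on $X$ and $\rho=1$ on $D$. Then $\rho\circ\psi^t=e^t\rho$, and $K_\sigma=\{\rho\leq\sigma\}$.
\end{set}

\begin{lem}
The function $\rho$ is continuous.
\end{lem}
\begin{proof}
Locally $\varphi-\frac1N\log|h|^2$ is smooth, for a holomorphic function $h$. The \L ojasiewicz gradient inequality for $h$ gives $\epsilon>0$ such that $-d\varphi(Z)\geq\epsilon e^{-\epsilon\varphi}$ near $D$. Hence $T=O(e^{-\epsilon R})$ on $\{\varphi\leq-R\}$. Let $T_R$ be the time at which the flow first enters this set. For large $R$, the flow is transverse to its boundary, so $e^{-T_R}$ is continuous. These functions converge uniformly to $\rho$.
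\end{proof}

\subsection{Floer Data from Potentials}
Fix $\sigma\in(0,1)$, and put $\kappa=1-\sigma$ and $H=\max(\rho-\sigma,0)$. Choose a smooth convex function $g$ with $g(x)=\max(x,0)$ for $|x|\geq1$. For $y\in\R$, define
\[
\Phi_y=\kappa\big(y+g(\varphi-y)\big),\qquad f_y=1-\kappa g'(\varphi-y),\qquad \Psi_y(x)=\psi^{\log f_y(x)}(x).
\]
We have $\sigma\leq f_y\leq 1$. Near $D$ we have $\Phi_y=\kappa y$, $f_y=1$ and $\Psi_y=\mathrm{id}$, so all three extend smoothly to $M$. For $y\geq0$, these equalities hold everywhere.

\begin{lem}\label{approx}
Each $\Psi_y$ is a diffeomorphism of $M$. The smooth functions $H_y=(f_y-\sigma)\circ\Psi_y^{-1}$ converge uniformly to $H$ as $y\to-\infty$.
\end{lem}
\begin{proof}
Since $\theta(Z)=0$, we have $\Psi_y^*\theta=f_y\theta$. Therefore
\[
\Psi_y^*\omega=f_y\omega+\kappa g''(\varphi-y)\,d\varphi\wedge d^c\varphi ,
\]
which is K\"ahler. So $\Psi_y$ is a covering map. It is homotopic to the identity, and hence a diffeomorphism.

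Next, $H_y\circ\Psi_y=f_y-\sigma$ and $H\circ\Psi_y=\max(f_y\rho-\sigma,0)$. Both vanish where $\varphi\geq y+1$. Elsewhere they differ by at most $1-\rho$, which tends to zero uniformly on $\{\varphi<y+1\}$.
\end{proof}

Now let $y=y(|z|)$ be a smooth function. We regard $\Phi$ and $\Psi$ as a function on, and a diffeomorphism of, the product of the domain with $M$. Put $\Omega=\omega+dd^c\Phi$ on this product. The \emph{datum associated to $y$} is given by
\[
J_z=(\Psi_{y(z)})_*J_M,\qquad G\,dt=-H_y\,d^cy .
\]

\begin{lem}\label{change}
A map $v$ is $J_M$-holomorphic if and only if $u(z)=\Psi_{y(z)}(v(z))$ is a solution for this datum. In that case $\mathcal E(u)=\int\tilde v^*\Omega$.
\end{lem}
\begin{proof}
Using $\theta(Z)=0$ again, we have, over $X$,
\[
\theta+d^c\Phi=f_y\theta+(f_y-\sigma)d^cy=\Psi^*(\theta+H_yd^cy).
\]
Hence $\Omega=\Psi^*(\omega-d(G\,dt))$ everywhere. As $\Omega$ has type $(1,1)$, the product complex structure preserves the $\Omega$-orthogonal complement of the fibres. So $\Psi$ takes it to the almost complex structure defined by the datum.
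\end{proof}

\begin{lem}\label{atom}
Let $y=y_0+m\log|z|^2$ on $\Delta\setminus0$, with $m>0$. Then $\Omega\geq\sigma\omega$, and every holomorphic $v:\Delta\to M$ satisfies
\[
\int_\Delta v^*\omega+\int_{\partial\Delta}\tilde v^*d^c\Phi=\int_{\Delta\setminus0}\tilde v^*\Omega+\kappa\min(m,\ord v).
\]
\end{lem}
\begin{proof}
As $y$ is harmonic, $\Omega=f_y\omega+\kappa g''\,d(\varphi-y)\wedge d^c(\varphi-y)\geq\sigma\omega$. Thus the sum of $\Phi\circ\tilde v$ and a potential for $v^*\omega$ is subharmonic on $\Delta\setminus0$. It differs from $\kappa\min(m,\ord v)\log|z|^2$ by a bounded function. It therefore extends subharmonically over $0$, and its Riesz measure has mass $\kappa\min(m,\ord v)$ there. Both sides of the formula compute the total mass of this measure.
\end{proof}

\subsection{Superheaviness}
\begin{lem}\label{generic}
Suppose that $K_M+\tau D$ is nef and $\kappa\tau<\lambda$. For each $m\in\mathbb N$ there is a Hamiltonian term $G^0$, supported over $\{2<|z|<3\}$, such that all solutions $v:\CP^1\to M$ for $(J_M,G^0)$ satisfy
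\[
\omega(v)\geq\kappa\min(m,\ord v)-n/\tau .
\]
\end{lem}
\begin{proof}
Let $\tau'=\lambda/\kappa>\tau$. The class $\tau'[\omega]-c_1(M)$ contains a K\"ahler form $\omega'$. A solution satisfies $\omega'(\partial_sv,\partial_tv)\geq-\frac14|X_{G^0}|^2_{\omega'}$. For any $\epsilon>0$, we therefore have $\tau'\omega(v)\geq c_1(v)-\epsilon$ if $G^0$ is small enough.

By Lemma \ref{transversality}, we may assume that $\jet$ is transverse to the strata of $\Cont^{\geq\mu}$ for all $\mu\leq m$. The space of solutions has real dimension $2n+2c_1(v)$ at $v$, so \eqref{mustata} gives $n+c_1(v)\geq\lambda\min(m,\ord v)$. It remains to choose $\epsilon$ with $(n+\epsilon)/\tau'\leq n/\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The case $\sigma=1$ is trivial, and $\max_{K_\sigma}G$ is right-continuous in $\sigma$. We may thus assume $0<\sigma<1$ and $\kappa\tau<\lambda$. For any $\epsilon>0$ we have $G\leq\max_{K_\sigma}G+\epsilon+mH$ for large $m$. So it suffices to show that $c(mH)\leq n/\tau$ for all $m\in\mathbb N$.

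Choose $y(|z|)$ equal to $m\log|z|^2$ for $|z|\leq1$, non-negative for $|z|\geq1$, and constant for $|z|\geq2$. Add the term $G^0$ of Lemma \ref{generic} to the associated datum, and restrict to the disc $S_\epsilon=\{|z|\geq\epsilon\}\subset\CP^1$. In the coordinate $1/z$, the Hamiltonian along $\partial S_\epsilon$ is $mH_{y(\epsilon)}$.

Extend this datum over a cylindrical end to a nearby non-degenerate Hamiltonian, keeping $\int\max_M|\partial_sG|\,ds\,dt$ over the end arbitrarily small. Apply (F1), and restrict the solution to $S_\epsilon$. By \eqref{energy} and Lemmas \ref{approx} and \ref{change}, we obtain solutions $v_\epsilon:S_\epsilon\to M$ for $(J_M,G^0)$ with
\[
\int_{S_\epsilon}\tilde v_\epsilon^*\big(\Omega-d(G^0dt)\big)\leq-c(mH)+o(1)\qquad(\epsilon\to0).
\]
By Lemma \ref{atom} and \eqref{energy}, the integrand is at least $\sigma$ times the energy density of $v_\epsilon$, minus a fixed smooth area form on $\CP^1$. The energies are therefore bounded. By Gromov compactness and removal of singularities, a subsequence converges, away from finitely many points, to a solution $v:\CP^1\to M$. Fatou's lemma, Stokes' theorem and Lemma \ref{atom} give
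\[
-c(mH)\geq\int_{\CP^1\setminus0}\tilde v^*\big(\Omega-d(G^0dt)\big)=\omega(v)-\kappa\min(m,\ord v)\geq-n/\tau .
\]
This proves \eqref{bound}, and superheaviness follows by homogenising.
\end{proof}

\section{Based Rational Curves}\label{based}

\subsection{Curves through a Very General Point}
\begin{set}\label{fano}
In this section and the next, $M$ is Fano, $[\omega]=c_1(M)$, and $\lambda=A_1/B_1<1$. The degree of a curve means its anticanonical degree.

The variety $Y$ is rationally connected \cite[V.2.13]{Ko}. By \cite[IV.3.9]{Ko}, there is a map $\gamma:\CP^1\to Y$ with $\gamma^*TY$ ample, such that $\gamma(0)$ lies on $E_1$ and no other $E_i$, and $\pi(\gamma(\infty))\in X$. Let $\nu$ be its order of contact with $E_1$ at $0$. For $k\geq1$ put
\[
m_k=k\nu B_1,\qquad a_k=k\nu A_1=\lambda m_k .
\]
Fix a large $\ell=\ell(k)$. Let $C_k\subset M_\ell$ be the closure of the image of the arcs in $Y$ which have order $k\nu$ along $E_1$ and miss the other $E_i$. It is an irreducible subvariety of $\Cont^{\geq m_k}$, of codimension $a_k$ in $M_\ell$, and is invariant under rescaling of $z$.
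\end{set}

Let $v_k(z)=\pi(\gamma(z^k+z^{k+\ell+2}))$, and let $d_k$ be its degree. Then $\jet(v_k)\in C_k$, and all summands of $v_k^*TM$ have degree at least $\ell+2$. In particular,
\begin{equation}\label{unobstructed}
H^1\big(v_k^*TM\otimes\mathcal O(-\ell-2)\big)=0 .
\end{equation}
Hence the deformations of $v_k$ which retain its jet and \eqref{unobstructed} send $\infty$ to every point of a dense Zariski open set $O_k\subset M$.

Choose a very general point $p\in X\cap\bigcap_kO_k$. All rational curves through $p$ are then free \cite[II.3.11]{Ko}. So the space $Q_d^\circ$ of degree $d$ holomorphic maps $v:\CP^1\to M$ with $v(\infty)=p$ is empty or smooth of pure dimension $d$.

\begin{lem}\label{dimension}
For all $d$ and $m$, we have $\dim\{v\in Q^\circ_d\mid\ord v\geq m\}\leq d-\lambda m$.
\end{lem}
\begin{proof}
Let $S$ be an irreducible variety of degree $d$ maps with $\ord\geq m$, on which evaluation at $\infty$ is dominant. Since $p$ is very general, it suffices to prove that $\dim S\leq n+d-\lambda m$.

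After shrinking $S$, we may assume that $S$ is smooth, that evaluation at $\infty$ is a submersion to $X$, and that the family lifts to $Y$. We may also assume that near $S\times0$ the equation of each $E_i$ pulls back to $z^{\nu_i}$ times a unit.

Fix $v\in S$, with lift $\hat v$. Let $\mathcal T\subset v^*TM$ be the subsheaf which is the image of $\hat v^*TY(-\log\sum E_i)$ near $0$, and all of $v^*TM$ elsewhere. Then $T_vS\subset H^0(\mathcal T)$. The determinant of $TY(-\log\sum E_i)\to\pi^*TM$ has divisor $\sum A_iE_i$, so
\[
\deg\mathcal T=d-\sum A_i\nu_i\leq d-\lambda\sum B_i\nu_i\leq d-\lambda m .
\]
Global sections span the fibre of $\mathcal T$ at $\infty$, so $\mathcal T$ has no negative summand. Thus $h^0(\mathcal T)=n+\deg\mathcal T$.
\end{proof}

It follows that the pullback $Q^\circ_{d,k}=\jet^*C_k$ is an effective cycle of pure dimension $d-a_k$ on $Q_d^\circ$, with support $\jet^{-1}(C_k)$.

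Embed $M$ in $\CP^r$ by $|ND|$, so that $ND=\{x_0=0\}$ and $p=[1:0:\dots:0]$. Let $\A_d$ be the space of tuples of polynomials $P=(P_0,\dots,P_r)$, where $P_0$ is monic of degree $Nd$ and the others have smaller degree. It is a vector space with origin $(z^{Nd},0,\dots,0)$. Rescaling of $z$ acts on it, and the coefficients of $z^{Nd-i}$ have weight $i$. We have $Q_d^\circ\subset\A_d$. Let $Q_d$ and $Q_{d,k}$ be the closures of $Q_d^\circ$ and $Q^\circ_{d,k}$, the latter with its multiplicities.

Multiplication by $z^{Nd_k}$ embeds $\A_d$ equivariantly in $\A_{d+d_k}$, as a coordinate subspace.

\begin{lem}\label{smoothing}
Under this embedding, each component of $Q_d$ is a component of $W\cap\A_d$ for some component $W$ of $Q_{d+d_k,k}$.
\end{lem}
\begin{proof}
Translations of $z$ preserve each component of $Q_d^\circ$, and $p\in O_k$. So a general $v$ in such a component has $v(0)\in O_k$. Attach to it a deformation $v'$ of $v_k$ with $v'(\infty)=v(0)$.

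View the resulting nodal curve as the central fibre of the blow-up of $\CP^1\times\C$ at $(z,\epsilon)=(0,0)$, with coordinate $z/\epsilon$ on the exceptional component. We deform the map while fixing its value at $z=\infty$ and its $\ell$-jet at $z/\epsilon=0$. The obstruction group vanishes, by \eqref{unobstructed} and $H^1(v^*TM\otimes\mathcal O(-1))=0$. Hence the map extends to nearby fibres \cite[II.1.7]{Ko}.

This gives points of $Q^\circ_{d+d_k,k}$ which converge to $v$ away from $z=0$. They therefore converge in $\A_{d+d_k}$ to $z^{Nd_k}$ times the tuple of $v$. So our component lies in some $W\cap\A_d$. It is a component of this intersection, because the open subset of tuples in $W\cap\A_d$ with no common zero, as elements of $\A_d$, is contained in $Q_d^\circ$.
\end{proof}

\subsection{Equivariant Volumes}
Write $H^*_{S^1}(pt)=\Q[\hbar]$, so that a line of weight $w$ has Euler class $w\hbar$.

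\begin{defn}[Equivariant Volume]
Let $\A$ be a representation of $\C^*$ with positive weights, and $W\subset\A$ an invariant cycle of pure dimension. Define $\vol W\in\Q$ by the formula
\[
[W]=\vol(W)\,\hbar^{-\dim W}\eu(\A)\in H^*_{S^1}(\A).
\]
\end{defn}

The volume is unchanged by linear embeddings of $\A$, and the origin has volume $1$. If $W$ is irreducible and $h$ is a homogeneous polynomial of weight $w$ which is non-zero on $W$, then $\vol(\mathrm{div}\,h|_W)=w\vol W$. By induction on dimension, every invariant subvariety has positive volume. We need a weighted form of B\'ezout's inequality, in which $\mult$ denotes Samuel multiplicity.

\begin{lem}\label{bezout}
Let $W\subset\A$ be irreducible and invariant. Let $\mathfrak a$ be an ideal generated by homogeneous polynomials with weights in $[1,w]$. For $b\geq0$,
\[
\sum_{W'}\mult(\mathfrak a,\mathcal O_{W,W'})\vol W'\leq w^b\vol W,
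\]
where $W'$ runs over the components of $W\cap V(\mathfrak a)$ of codimension $b$ in $W$.
\end{lem}
\begin{proof}
This is clear if $b=0$ or $W\subset V(\mathfrak a)$. Otherwise choose a generator $h$ which is non-zero on $W$, and write $\mathrm{div}\,h|_W=\sum n_iW_i$. By \cite[Theorems 14.7 and 14.9]{Ma},
\[
\mult(\mathfrak a,\mathcal O_{W,W'})\leq\mult(\mathfrak a,\mathcal O_{W,W'}/h)=\sum_{W_i\supset W'}n_i\mult(\mathfrak a,\mathcal O_{W_i,W'}).
\]
Since $\sum n_i\vol W_i\leq w\vol W$, the result follows by induction on $b$.
\end{proof}

\begin{lem}\label{volumes}
There is a constant $\Lambda$ such that, for all $d$ and $k$,
\begin{align}
\vol Q_d&\leq(\Lambda/d)^d\qquad(d\geq1),\label{v1}\\
\vol Q_{d,k}&\leq(Nd)^{a_k}\vol Q_d,\label{v2}\\
\vol Q_d&\leq(N(d+d_k))^{d_k-a_k}\vol Q_{d+d_k,k}.\label{v3}
\end{align}
\end{lem}
\begin{proof}
Suppose $M\subset\CP^r$ is cut out by forms of degree $b$. Substituting $P(z)$ into them gives equations on $\A_d$ with weights in $[1,bNd]$. The space $Q_d$ is a union of components of their zero set, in which $Q_d^\circ$ is open. Since $\vol\A_d=((Nd)!)^{-r-1}$, Lemma \ref{bezout} gives
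\[
\vol Q_d\leq(bNd)^{(r+1)Nd-d}\,((Nd)!)^{-r-1}.
\]
Stirling's formula yields \eqref{v1}.

For \eqref{v2}, we may assume $d\geq m_k$, since otherwise $Q_{d,k}=0$. Let $\mathfrak a$ be generated by the lowest $Nm_k$ coefficients of $P_0$. On $Q_d^\circ$ it cuts out the locus $\ord\geq m_k$, and is contained in the pullback of the ideal of $C_k$. By Lemma \ref{dimension}, each component $W'$ of $Q_{d,k}$ is a component of $Q_d\cap V(\mathfrak a)$. Its coefficient in $Q_{d,k}$ is at most the length of $\mathcal O_{Q_d,W'}/\mathfrak a$, by \cite[Proposition 7.1]{Fu}. This length is at most $\mult(\mathfrak a,\mathcal O_{Q_d,W'})$, because the local ring is regular. Now apply Lemma \ref{bezout}.

Finally, \eqref{v3} follows from Lemma \ref{smoothing} and Lemma \ref{bezout}, applied to the ideal of $\A_d\subset\A_{d+d_k}$.
\end{proof}

\begin{prop}\label{growth}
The series
\[
I_0(\hbar)=\sum_{d\geq0}\vol(Q_d)\,\hbar^{-d},\qquad I_k(\hbar)=\sum_{d\geq0}\vol(Q_{d,k})\,\hbar^{a_k-d}
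\]
converge for $\hbar>0$. For each $k$, the ratio $I_k/I_0$ stays between two positive constants as $\hbar\to0^+$.
\end{prop}
\begin{proof}
For $d>2\Lambda/\hbar$, the $d$-th terms are at most $2^{-d}$ and $(Nd\hbar)^{a_k}2^{-d}$ respectively, by \eqref{v1} and \eqref{v2}. These tails converge and tend to zero with $\hbar$, whereas $I_0\geq\vol Q_0=1$.

Now let $d\leq2\Lambda/\hbar$. By \eqref{v2}, the $d$-th term of $I_k$ is at most $(Nd\hbar)^{a_k}$ times that of $I_0$. By \eqref{v3}, the $d$-th term of $I_0$ is at most $(N(d+d_k)\hbar)^{d_k-a_k}$ times the $(d+d_k)$-th term of $I_k$. Both factors are bounded, since $d_k\geq m_k>a_k$.
\end{proof}

\section{Contact Classes}\label{classes}

\subsection{Two Constraints}
An \emph{equivariant datum} is a family of data on $\CP^1$ parametrised by $w\in S^{2j+1}$, invariant under simultaneous rotation of $w$ and $z$. Its moduli spaces consist of pairs $(w,u)$, with $u$ a solution for the datum at $w$, modulo the free action of $S^1$. They map to $\CP^j$, whose hyperplane class is $\hbar$. The datum is \emph{small} if $\int\max_M|\partial_sG|\,ds\,dt<1$ for every $w$. By \eqref{energy}, solutions for small data have degree $d\geq0$ and energy at most $d+1$.

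We use the standard compactness, gluing and pseudocycle theorems for monotone manifolds \cite[Chapters 4--6, 8, 10]{MS}, in families over $\CP^j$. What needs checking is that the following two constraints behave well under bubbling.

\begin{defn}[Contact Constraint]
The constraint $(C_k)$ requires the datum to be trivial near $0$, and $\jet(u)\in C_k$.
\end{defn}

The second constraint forces the main component of a curve to pass through $p$. Fix a degree bound $\bar d$. Let $\Delta_\infty=\CP^1\setminus\Delta$, and let $\omega_{FS}$ give area $1$ to lines in $\CP^r$. Choose $\mathcal B\geq N\bar d$ which bounds the $\omega_{FS}$-area of all holomorphic maps $\Delta_\infty\to M$ with $\omega$-area at most $\bar d+1$.

Choose smooth compactly supported functions $\chi_0,\chi_1,\ldots$ on $\Delta_\infty$ as follows. The function $\chi_0$ is radial and non-negative, and equals $1$ near $\infty$. Each of the others is complex-valued and transforms under rotation by a non-trivial character. Any finite measure annihilating $\chi_1,\chi_2,\ldots$ is rotation invariant.

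Fix a smooth embedding $\iota$ of $\CP^r$ in a Euclidean space, and a rotation invariant area form $dA$ on $\CP^1$. For $u:\Delta_\infty\to\CP^r$, put
\[
\alpha(u)=\int\chi_0\,u^*\omega_{FS},\qquad
F_l(u)=\left(\int\chi_i\,\iota(u)\,dA,\ \int\chi_i\,u^*\omega_{FS}\right)_{1\leq i\leq l}.
\]
The map $F_l$ is equivariant, with values in a complex representation $U_l$ of $S^1$ with no zero weights. In particular $\eu(U_l)\neq0$.

\begin{lem}\label{gap}
For large $l$, no holomorphic $u:\Delta_\infty\to\CP^r$ of area at most $\mathcal B$ has both $|F_l(u)|\leq1/l$ and $\alpha(u)\in[\frac14,\frac34]$.
\end{lem}
\begin{proof}
Suppose that such maps $u_l$ exist for arbitrarily large $l$. A subsequence converges to a holomorphic map $u$ away from finitely many points $z_i$, and $u_l^*\omega_{FS}\to u^*\omega_{FS}+\sum n_i\delta_{z_i}$ with $n_i\in\mathbb N$. Both $u$ and the limiting measure are rotation invariant. So $u$ is constant, and the only possible atom is at $\infty$. Then $\alpha(u_l)$ tends to an integer, a contradiction.
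\end{proof}

Fix such an $l$ with $\dim U_l\geq\bar d$, and write $F=F_l$ and $U=U_l$.

\begin{defn}[Point Constraint]
Choose an equivariant map $\eta:S^{2j+1}\to U$ with $|\eta|<1/l$. For curves of degree at most $\bar d$, the constraint $(P)$ requires the datum to be small and trivial on $\Delta_\infty$, and
\[
u(\infty)=p,\qquad\alpha(u)<\tfrac12,\qquad F(u)=\eta(w).
\]
\end{defn}

\begin{lem}\label{compactness}
Impose $(C_k)$, $(P)$ or both. For generic choices, or generic paths of choices, the moduli spaces are cut out transversely, stratum by stratum of $C_k$. A limit without bubbles satisfies the same constraints. The main components of limits with bubbles lie in the images of countably many manifolds, each of real dimension at least two less than the expected dimension.
\end{lem}
\begin{proof}
Transversality, here and for the spaces of limits described below, follows from Lemma \ref{transversality} and a generic choice of $\eta$. By Lemma \ref{gap}, $(P)$ implies $\alpha<\frac14$. So $(P)$ is a closed condition, and it prevents bubbling at $\infty$.

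Let $u$ be the main component of a limit. A bubble tree of degree $\delta\geq1$ lowers the index of the main component by $2\delta$. This suffices unless the tree affects a constraint, which can happen in two ways.

Suppose that $(C_k)$ is imposed and the tree forms at $0$. Then $\ord u\geq m_k-\delta$. This is trivial if $u$ maps a neighbourhood of $0$ into $D$. Otherwise, on a small disc, the converging maps have intersection number $\ord u+\delta$ with $D$, and this is at least $m_k$ by positivity of intersections. By \eqref{mustata}, $u$ satisfies a condition of complex codimension at least
\[
\lambda(m_k-\delta)>a_k-\delta .
\]
Here we use $\lambda<1$. The codimension is an integer, so the real dimension drops by at least $2$.

Suppose that $(P)$ is imposed and the tree forms at $z_0\in\Delta_\infty\setminus\infty$. The equation $F=\eta(w)$ persists, with $N\delta$ times the unit mass at $z_0$ added to $u^*\omega_{FS}$. The position $z_0$ adds two parameters, so the dimension drops by $2\delta-2$. This suffices if $\delta\geq2$.

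If $\delta=1$, then $u(z_0)$ lies on a rational curve of degree $1$. These curves form a bounded family and are not free, so they lie in a hypersurface which misses $p$. As $u(\infty)=p$, the pullback by $u$ of a local equation vanishes at $z_0$ to some finite order $i$. The vanishing of its $(i-1)$-st derivative is a transverse condition on $z_0$. This removes the two extra parameters.

The contributions of distinct bubble trees add, which proves the lemma.
\end{proof}

Now impose only $(C_k)$, and take $J$ to be a fixed generic structure near $\infty$. By Lemma \ref{compactness}, and the usual treatment of chains of simple spheres at $\infty$, the map $(u(\infty),[w])$ on degree $d$ solutions is a pseudocycle in $M\times\CP^j$. Its bordism class is independent of the datum. Its Poincar\'e duals are compatible as $j$ varies, and define a class $b_{k,d}\in H^*(M)[\hbar]$ of degree $2(a_k-d)$. Using small data, we see that $b_{k,d}=0$ for $d<0$.

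\begin{defn}[Contact Class]
The $k$-th contact class is $b_k=\sum_{d=0}^{a_k}b_{k,d}\,q^d\in H^*(M)[q,\hbar]$.
\end{defn}

In the same way, imposing only $(P)$ and evaluating at $0$ defines a class $\xi=\sum_{d=0}^{\bar d}\xi_dq^d\in H^*(M)[q,\hbar]$. It does not depend on $k$.

\subsection{Non-Vanishing}
\begin{prop}\label{pairing}
For every $k\geq1$,
\[
\int_Mb_k\cup\xi\equiv\eu(U)\sum_{d}\vol(Q_{d,k})\,q^d\hbar^{a_k-d}\pmod{q^{\bar d+1}}.
\]
\end{prop}
\begin{proof}
Fix $d\leq\bar d$ and take $j=\dim U+a_k-d$. The moduli space of degree $d$ solutions satisfying both constraints has dimension zero. By Lemma \ref{compactness}, its signed count $\mathcal N$ is independent of the small datum and of $\eta$. We compute it in two ways.

First, glue sufficiently small data defining $b_k$ and $\xi$, joining $\infty$ on the first sphere to $0$ on the second by a long neck. This is compatible with rotation. Generically the two pseudocycles meet transversely and away from their limit sets. Both constraints depend smoothly on the restriction of $u$ to compact sets away from the neck. The gluing theorem therefore identifies $\mathcal N$ with the coefficient of $q^d\hbar^j$ in $\int_Mb_k\cup\xi$.

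Second, consider the trivial datum. Its solutions through $p$ are regular, and form the spaces $Q^\circ_{d'}$. Lemma \ref{dimension} supplies the same dimension bounds as transversality to the contact loci. So, for generic $\eta$, the count in the proof of Lemma \ref{compactness} excludes all limits with bubbles. This includes limits of solutions for data tending to the trivial one, and points of $Q_{d,k}\setminus Q^\circ_{d,k}$.

There remain finitely many transverse solutions of $F=\eta(w)$, $\alpha<\frac12$, at smooth points of the support of $(S^{2j+1}\times Q^\circ_{d,k})/S^1$. Under a small generic perturbation of the datum, each contributes its sign times the local intersection multiplicity of $\jet$ with $C_k$. That multiplicity is the coefficient of its component in $Q^\circ_{d,k}$. Thus $\mathcal N$ is the algebraic number of such solutions on the cycle $(S^{2j+1}\times Q_{d,k})/S^1$.

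To evaluate this, extend $F$ and $\alpha$ continuously to $\A_d$, counting common zeros of the $P_i$ as atoms of $u^*\omega_{FS}$. A sequence diverging in $\A_d$ has a subsequence which acquires an atom at $\infty$, so $\{\alpha\leq\frac12\}$ is compact. Tuples without common zeros are dense, so Lemma \ref{gap} gives $|F|\geq1/l$ on $\{\alpha=\frac12\}$. Hence the Thom class of $U$, pulled back to $\{\alpha<\frac12\}$ and extended by zero, is a compactly supported equivariant class $\Theta$ on $\A_d$. The number $\mathcal N$ is the coefficient of $\hbar^j$ in $\int_{Q_{d,k}}\Theta$.

Both $F$ and $\alpha$ vanish at the origin of $\A_d$, so $\Theta$ restricts there to $\eu(U)$. By the Thom isomorphism, $\Theta$ is $\eu(U)/\eu(\A_d)$ times the Thom class of $\A_d$. The definition of volume now gives
\[
\int_{Q_{d,k}}\Theta=\eu(U)\vol(Q_{d,k})\,\hbar^{a_k-d}.
\]
For degree reasons, the coefficients of $q^d$ on both sides of the proposition are multiples of $\hbar^j$, so they agree.
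\end{proof}

\begin{prop}\label{nonvanishing}
There exists $j$ such that no $b_k$ is divisible by $\hbar^{j+1}$.
\end{prop}
\begin{proof}
Let $\mathcal W$ be the $\Q[q,\hbar]$-submodule of $H^*(M)[q,\hbar]$ generated by all the $b_k$. By the Artin--Rees lemma, there exists $j$ with
\[
\mathcal W\cap\hbar^{j+1}H^*(M)[q,\hbar]\subset\hbar\mathcal W .
\]
If $\hbar^{j+1}$ divides $b_k$, there is thus a finite relation $b_k=\hbar\sum_if_i(q,\hbar)b_i$. By Proposition \ref{pairing}, the series $\sum_d\vol(Q_{d,i})q^d\hbar^{a_i-d}$ satisfy the same relation modulo $q^{\bar d+1}$. As $\bar d$ is arbitrary, they satisfy it exactly. Setting $q=1$ gives
\[
I_k(\hbar)=\hbar\sum_if_i(1,\hbar)I_i(\hbar).
\]
Divide by $I_0$ and let $\hbar\to0^+$. By Proposition \ref{growth}, the right side tends to zero and the left side does not.
\end{proof}

\section{Main Theorem}\label{mainsec}

\begin{prop}\label{divisibility}
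Suppose we are in Setting \ref{fano}, and that $K_\sigma$ is superheavy for some $0<\sigma<1-\lambda$. Then for each $j$, the class $b_k$ is divisible by $\hbar^{j+1}$ for all large $k$.
\end{prop}
\begin{proof}
Write $m=m_k$ and $c_k=c(mH)\geq0$. Since $H$ vanishes on $K_\sigma$, we have $c_k=o(m)$ as $k\to\infty$. By Lemma \ref{approx}, we can choose $y_0$, and a small non-degenerate perturbation $G$ of $-mH_{y_0}$, with $|G+mH|\leq1$. Then $c(G)\leq1$ and $c(\overline G)\leq c_k+1$.

\emph{The complex.} Grade $CF(G)$ so that $[M]$ has degree $2n$, and let $q$ have degree $-2$ and action $-1$. We use the Borel model of the $S^1$-equivariant Floer complex over $\CP^j$ \cite{BO,Se}. It is
\[
\bigoplus_{i=0}^jCF(G)\,e_i,\qquad\partial(x\,e_i)=\sum_{i'=i}^j(\partial_{i'-i}x)\,e_{i'},
\]
where $e_i$ is the critical point of index $2j-2i$ of the standard Morse function on $\CP^j$, and $\partial_0$ is the Floer differential. The other terms count cylinders coupled to gradient lines, for an equivariant family of Hamiltonians. We take this family close to the autonomous function $-mH_{y_0}$. By \eqref{energy}, we may then assume that $\partial$ raises action by at most $1$.

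\emph{The cycle.} Choose a smooth radial function $y$ on $\Delta$, equal to $0$ near $0$ and to $y_0+m\log|z|^2$ near $\partial\Delta$. The associated datum is rotation invariant and trivial near $0$. Its Hamiltonian on $\partial\Delta$ is $-mH_{y_0}$. Extend it to equivariant PSS data on $\C$, coupled to half-infinite gradient lines in $\CP^j$. We make all perturbations outside $\Delta$, keeping $\int\max_M|\partial_sG|\,ds\,dt\leq1$ over that region.

Count the rigid solutions satisfying $(C_k)$. The proof of Lemma \ref{compactness} excludes bubbling in moduli spaces of dimension at most one. So the count is a cycle $x=\sum x_ie_i$, with $\deg x_i=2n-2a_k+2i$. By Lemmas \ref{change} and \ref{atom} and Stokes' theorem, each solution has $\mathcal E(u|_\Delta)\geq\kappa m$. Therefore $x$ has action at most $-\kappa m+1$.

Gluing these planes to those defining the inverse PSS map gives spheres satisfying $(C_k)$, for an equivariant datum. Hence the inverse PSS map sends $[x]$ to the Poincar\'e dual of $b_k$ modulo $\hbar^{j+1}$. It remains to show that $x$ is a boundary.

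\emph{The estimate.} A non-zero quantum homology class $a$ of degree at least $2n-2a_k$ involves only powers $q^d$ with $d\leq a_k=\lambda m$. So $c(a,0)\geq-\lambda m$, and (F2) gives
\begin{equation}\label{threshold}
c(a,G)\geq-\lambda m-c_k-1 .
\end{equation}
Since $\kappa>\lambda$ and $c_k=o(m)$, for large $k$ we have
\begin{equation}\label{room}
-\kappa m+1+j(c_k+3)<-\lambda m-c_k-1 .
\end{equation}
Suppose that $i\leq j$, and that $x$ is homologous to a cycle $x^{(i)}$ with no components along $e_0,\dots,e_{i-1}$ and action at most $-\kappa m+1+i(c_k+3)$. This holds for $i=0$.

The $e_i$-component of $x^{(i)}$ is a $\partial_0$-cycle. By \eqref{threshold} and \eqref{room}, it is a boundary. By (F3), it has a primitive $x'$ whose action exceeds its own by at most $c_k+2$. Then $x^{(i+1)}=x^{(i)}-\partial(x'e_i)$ satisfies the hypothesis for $i+1$. By induction, $x$ is homologous to $x^{(j+1)}=0$.
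\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\sigma\geq1-\lambda$, apply Theorem \ref{general} with $\tau=1$. Conversely, suppose that $K_\sigma$ is superheavy and $\sigma<1-\lambda$, so that $\lambda<1$. Enlarging $\sigma$, we may assume $\sigma>0$. Then Proposition \ref{divisibility} contradicts Proposition \ref{nonvanishing}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heavy}]
A compact set is superheavy if every compact set disjoint from it has vanishing relative symplectic cohomology \cite[Corollary 1.3]{AD}. A compact set with non-vanishing relative symplectic cohomology is heavy \cite[Theorem 1.7]{MSV}.

Put $\sigma_{crit}=1-\lambda$. By Theorem \ref{main}, the set $\{\rho>\sigma\}$ contains a heavy set for each $0\leq\sigma<\sigma_{crit}$. Hence $\zeta(\rho)\geq\sigma_{crit}$. The triangle inequality makes $\zeta$ subadditive on functions of a single smooth Hamiltonian, and so, by approximation, on functions of $\rho$. Thus
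\[
0\leq\zeta(\rho-\sigma_{crit})\leq\zeta(-|\rho-\sigma_{crit}|)+2\zeta\big(\max(\rho-\sigma_{crit},0)\big).
\]
The last term vanishes by Theorem \ref{main}. Let $\Sigma=\{\rho=\sigma_{crit}\}$, which is the boundary of $K_{\sigma_{crit}}$. For any $G$ and $\epsilon>0$, we have $G\geq\min_\Sigma G-\epsilon-m|\rho-\sigma_{crit}|$ for large $m$. It follows that $\zeta(G)\geq\min_\Sigma G$.
\end{proof}

\section{Examples}\label{examples}

\subsection{Cubic Surfaces}
Let $D$ be a hyperplane section of a smooth cubic surface. By Theorem \ref{main}, the skeleton is superheavy exactly when $D$ has at worst nodes. Otherwise $D$ has a cusp, a tacnode or an ordinary triple point, with $\lct$ equal to $\frac56$, $\frac34$ or $\frac23$. The smallest superheavy $K_\sigma$ then has $\sigma=\frac16$, $\frac14$ or $\frac13$ respectively, and its boundary is heavy.

\subsection{The Neighbourhoods of Gathercole}
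Let $D\subset\CP^2$ consist of $k\geq3$ concurrent lines, each with coefficient $3/k$. Then $\lct=\frac23$. The discriminant quartic in $\CP^3$, whose skeleton is the Chiang Lagrangian, has transverse cusps along its singular curve, so $\lct=\frac56$. The volume fractions $\frac19$ and $\frac1{216}$ obtained in \cite{G} are therefore the smallest possible among the sets $K_\sigma$.

\subsection{Necessity of the Hypotheses}
Let $D$ be $\frac32$ times the Fermat conic in $\CP^2$. The pair is not log canonical, but its skeleton $\mathbb{RP}^2$ is superheavy over $\mathbb F_2$ \cite{EP}. So Theorem \ref{main} does not hold over every field.

Finally, let $M=\CP^1\times\CP^1$, with round factors of areas $4$ and $2$. Put
\[
D_1=(2[0]+2[\infty])\times\CP^1+\CP^1\times([0]+[\infty]),
\]
\[
D_2=(2[0]+2[\infty])\times\CP^1+\CP^1\times2[0].
\]
Both divisors have $\lct=\frac12$, and Theorem \ref{general} with $\tau=1$ shows that $K_{1/2}$ is superheavy. For $D_2$ this is optimal: when $\sigma<\frac12$, the set $K_\sigma$ is the product of an annulus and a displaceable disc. For $D_1$ the skeleton is the product of the equators, which is itself superheavy \cite{EP}. Thus the bound in Theorem \ref{general} can be attained for non-monotone classes, but the threshold there is not determined by $\lct(M,D)$.

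\begin{thebibliography}{99}
\bibitem{AD} H. Alizadeh and Y. Deshmukh, Relative symplectic cohomology and spectral capacity, arXiv:2612.42663.
\bibitem{BSV} M. S. Borman, N. Sheridan and U. Varolgunes, Quantum cohomology as a deformation of symplectic cohomology, \emph{J. Fixed Point Theory Appl.} 24 (2022).
\bibitem{BO} F. Bourgeois and A. Oancea, $S^1$-equivariant symplectic homology and linearized contact homology, \emph{Int. Math. Res. Not.} (2017).
\bibitem{Br} A. Braverman, Instanton counting via affine Lie algebras I, \emph{CRM Proc. Lecture Notes} 38 (2004).
\bibitem{ELM} L. Ein, R. Lazarsfeld and M. Musta\c t\u a, Contact loci in arc spaces, \emph{Compos. Math.} 140 (2004).
\bibitem{EP} M. Entov and L. Polterovich, Rigid subsets of symplectic manifolds, \emph{Compos. Math.} 145 (2009).
\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory, \emph{Mem. Amer. Math. Soc.} 260 (2019).
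\bibitem{Fu} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.
\bibitem{GP} S. Ganatra and D. Pomerleano, A log PSS morphism with applications to Lagrangian embeddings, \emph{J. Topol.} 14 (2021).
\bibitem{G} E. Gathercole, Superheavy skeleta for non-normal crossings divisors, arXiv:2408.13187.
\bibitem{Gi} A. Givental, Equivariant Gromov--Witten invariants, \emph{Int. Math. Res. Not.} (1996).
\bibitem{JK} H. Jo and J. Kang, Biran decomposition and relative symplectic cohomology, arXiv:2610.01334.
\bibitem{KS} A. Kislev and E. Shelukhin, Bounds on spectral norms and barcodes, \emph{Geom. Topol.} 25 (2021).
\bibitem{Ko} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.
\bibitem{MSV} C. Y. Mak, Y. Sun and U. Varolgunes, A characterization of heaviness in terms of relative symplectic cohomology, \emph{J. Topol.} 17 (2024).
\bibitem{Ma} H. Matsumura, \emph{Commutative Ring Theory}, Cambridge University Press, 1986.
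\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, 2nd ed., AMS, 2012.
\bibitem{McL} M. McLean, Floer cohomology, multiplicity and the log canonical threshold, \emph{Geom. Topol.} 23 (2019).
\bibitem{Mu} M. Musta\c t\u a, Singularities of pairs via jet schemes, \emph{J. Amer. Math. Soc.} 15 (2002).
\bibitem{Se} P. Seidel, Connections on equivariant Hamiltonian Floer cohomology, \emph{Comment. Math. Helv.} 93 (2018).
\bibitem{Sun} Y. Sun, Index-bounded relative symplectic cohomology, \emph{Algebr. Geom. Topol.} 24 (2024).
\bibitem{TV} D. Tonkonog and U. Varolgunes, Super-rigidity of certain skeleta using relative symplectic cohomology, arXiv:2003.07486.
\end{thebibliography}

\end{document}
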